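\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calZ}{\mathcal Z}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The conformal spectrum of the four-state Potts model and of the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the whole low-lying spectrum, with multiplicities, of the critical four-state Potts model and of the spin-$\frac12$ Heisenberg antiferromagnetic chain. The limits are the spectra of the $c=1$ orbifold theory and of the $SU(2)_1$ Wess--Zumino--Witten theory, respectively. Both results come from the exact asymptotics of the torus partition function of the six-vertex model at $\Delta=-1$, which we obtain from the convergence of its loops to CLE(4).
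\end{abstract}

\section{Introduction}

\subsection{Motivation}

A Conformal Field Theory (CFT) comes with a central charge $c$ and a list of scaling dimensions $x_i$. For a critical lattice model, these numbers should be visible in the transfer matrix of a cylinder of circumference $N$, whose leading eigenvalues are predicted to be
\[
\exp\Big(fN-\frac{2\pi}{N}\Big(x_i-\frac c{12}\Big)+o\Big(\frac1N\Big)\Big)
\]
\cite{Aff86,BCN86,Car86}. Accordingly, the partition function on a torus should converge to a modular invariant function once its exponential growth is removed. Explicit predictions go back to the 1980s, both for the Potts model \cite{DSZ87} and for the Heisenberg chain \cite{AGSZ89}. They say which CFT describes the model, a task singled out in \cite{DKLM26} as a basic step in relating lattice models to field theory.

Such statements are known for free fermions, for instance the Ising model \cite{FF69} and dimers \cite{KSW16}. The central charge has also been computed for weak perturbations of the Ising model \cite{GM13}. For the XXZ chain, Kozlowski \cite{Koz18} justified the expansion for families of Bethe states with real roots. An analysis of given Bethe states does not show that the list is complete, and at zero magnetic field most low-lying states involve complex roots.

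Scaling limits of interacting models have recently come within reach. The six-vertex height function converges to the Gaussian Free Field (GFF) in the plane \cite{DKLM26} and in simply connected domains \cite{ADCHLM26a}. Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADCHLM26b} deduced that the loops of the random-cluster model with $q=4$ converge to CLE(4). Dobrushin interfaces and whole-plane loops were treated for all $1\le q\le4$ in \cite{OAI26a}. These theorems concern particular observables. They leave open the existence of further low-lying states which those observables do not detect, and they do not give partition functions.

In this paper we rule out such states at $q=4$ and compute the spectrum. To our knowledge, this is the first complete determination of the conformal spectrum of a lattice model away from free fermions. The proof uses that the loops of CLE(4) are disjoint and are determined by the GFF. It does not cover $q<4$, and it gives no rate of convergence.

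\subsection{Definition of the six-vertex model on a torus}

Index the faces of the square lattice by $\Z^2$. A \emph{height function} is a map $h:\Z^2\to\Z$ with $h(x,y)\equiv x+y \pmod 2$ that changes by $\pm1$ between adjacent faces. A vertex is a \emph{saddle} if both pairs of diagonally opposite faces around it have equal heights.

Let $N,M>0$ and $s$ be even integers. For $m,n\in\Z$, consider the height functions, modulo even constants, such that
\[
h(x+N,y)=h(x,y)+2m,\qquad h(x+s,y+M)=h(x,y)+2n .
\]
Let $Z_{m,n}(N,M,s)$ be the sum over these functions of $2^{\#\text{saddles}}$, where saddles are counted in one period. Then $Z:=\sum_{m,n}Z_{m,n}$ is the partition function of the six-vertex model with weights $\mathbf a=\mathbf b=1$ and $\mathbf c=2$ on the torus with periods $(N,0)$ and $(s,M)$. Its free energy is \cite{Lie67,DKKMT22}
\begin{equation}\label{eq:f}
f:=\lim_{N\to\infty}\frac{\log Z(N,N,0)}{N^2}=2\log\frac{2\,\Gamma(5/4)}{\Gamma(3/4)} .
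\end{equation}
We write $T$ for the row-to-row transfer matrix. It is symmetric and preserves $m$, which we call the \emph{sector}.

\subsection{The partition function and the spectrum}

Let $\eta$ be the Dedekind function. For $\Im\tau>0$ and $g>0$, set
\[
\calZ^{g}_{m,n}(\tau):=\sqrt{\frac g{\Im\tau}}\,\frac1{|\eta(\tau)|^2}\exp\Big(-\pi g\frac{|n-m\tau|^2}{\Im\tau}\Big),
\qquad \calZ^g:=\sum_{m,n\in\Z}\calZ^g_{m,n}.
\]
The function $\calZ^g$ is modular invariant. It is the partition function of a compactified free boson, and $\calZ^1$ is that of the $SU(2)_1$ Wess--Zumino--Witten theory.

\begin{theorem}[Torus partition function]\label{thm:main}
Let $N,M,s$ be even, with $N\to\infty$ and $(s+iM)/N\to\tau$, where $\Im\tau>0$. Then, for all $m,n\in\Z$,
\[
e^{-fMN}Z_{m,n}(N,M,s)\longrightarrow\calZ^1_{m,n}(\tau)
\qquad\text{and}\qquad
e^{-fMN}Z(N,M,s)\longrightarrow\calZ^1(\tau).
\]
\end{theorem}

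Let $p$ denote the partition function of the integers. For $m\in\Z$, let $x_{m,0}\le x_{m,1}\le\cdots$ be the list of the numbers
\begin{equation}\label{eq:levels}
\frac{e^2+m^2}2+a+b,\qquad e\in\Z,\quad a,b\ge0,
\end{equation}
in which the triple $(e,a,b)$ is counted $p(a)p(b)$ times.

\begin{corollary}[Spectrum of the transfer matrix]\label{cor:spectrum}
Let $\Lambda_{m,0}\ge\Lambda_{m,1}\ge\cdots$ be the moduli of the eigenvalues of $T$ in the sector $m$. For fixed $m$ and $i$, as $N\to\infty$ through even values,
\[
\log\Lambda_{m,i}=fN-\frac{2\pi}N\Big(x_{m,i}-\frac1{12}\Big)+o\Big(\frac1N\Big).
\]
The same holds for the full spectrum, with the lists \eqref{eq:levels} merged over $m$.
\end{corollary}

\subsection{The four-state Potts model}

For a graph $G=(V,E)$, the partition function of the four-state Potts model at the critical value $\beta_c=\log3$ is
\[
Z_{\rm Potts}(G):=\sum_{\sigma\in\{1,\dots,4\}^V}3^{\#\{xy\in E\,:\,\sigma_x=\sigma_y\}} .
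\]

\begin{corollary}[Modular invariant limit of the Potts model]\label{cor:potts}
Let $\mathbb L\subset\Z^2$ be a sublattice of finite index, let $\tau$ be the modulus of $\mathbb C/\mathbb L$, and let $G_L=\Z^2/L\mathbb L$ have vertex set $V_L$. As $L\to\infty$ through even values,
\[
(2e^{2f})^{-|V_L|}\,Z_{\rm Potts}(G_L)\longrightarrow\calZ_{\rm Potts}(\tau):=\tfrac12\big(3\calZ^4(\tau)-\calZ^1(\tau)\big).
\]
Write $\calZ_{\rm Potts}(it)=\sum_ie^{-2\pi t(x_i-1/12)}$ with $x_0\le x_1\le\cdots$. The $i$-th eigenvalue of the Potts transfer matrix of even width $N$ is
\[
(2e^{2f})^N\exp\Big(-\frac{2\pi}N\Big(x_i-\frac1{12}\Big)+o\Big(\frac1N\Big)\Big).
\]
\end{corollary}

This is the formula predicted in \cite{DSZ87}. The list of dimensions starts with $0$, then $\frac18$ three times, then $\frac12$. The proof also shows that, in the random-cluster model on $G_L$, the probability that one cluster contains two independent non-contractible cycles tends to $4(\calZ^4-\calZ^1)/(3\calZ^4-\calZ^1)$, as predicted in \cite{Arg02}.

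\subsection{The Heisenberg chain}

Let $H_N:=\sum_{j\in\Z/N\Z}\vec S_j\cdot\vec S_{j+1}$ act on $(\mathbb C^2)^{\otimes N}$, where $\vec S=\frac12\vec\sigma$ and $\vec\sigma$ is the vector of Pauli matrices.

\begin{theorem}[Spectrum of the Heisenberg antiferromagnet]\label{thm:heis}
Let $E_{m,0}\le E_{m,1}\le\cdots$ be the eigenvalues of $H_N$ on the subspace $\sum_jS^z_j=m$. For fixed $m$ and $i$, as $N\to\infty$ through even values,
\[
E_{m,i}=N\Big(\frac14-\log2\Big)+\frac{\pi^2}N\Big(x_{m,i}-\frac1{12}\Big)+o\Big(\frac1N\Big).
\]
The same holds for the full spectrum, with the lists \eqref{eq:levels} merged over $m$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}

The main step is to show that every low-lying eigenvector of $T$, divided by the Perron eigenvector, is asymptotically a function of the macroscopic height function. The eigenvalue ratios in each sector are then those of a Gaussian Markov process. The top eigenvalues are found last, by exchanging the two directions of the torus as in \cite{BCN86,Car86}.

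Lengths are divided by $N$ throughout. We pass to subsequences along which tight families converge jointly in law, and call the result a \emph{joint limit}. This is harmless because the final limits are explicit.

\subsection{Loops and known results}

At each vertex, join two diagonally opposite faces of equal height. There are two ways to do this at a saddle and one way elsewhere. The joins between even faces form a percolation configuration $\omega$, and those between odd faces form its dual. The interfaces are loops, which we orient so that the larger height is on their left. In this way the six-vertex measure is the image of the uniform measure on oriented loop configurations \cite{BKW76}. Unoriented configurations have weight $2^\ell$, where $\ell$ is the number of loops, and the orientations are independent and fair.

Let $V$ be the set of even faces and $k(\omega)$ the number of clusters. On the torus, Euler's formula gives
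\begin{equation}\label{eq:euler}
2^{|\omega|}4^{k(\omega)}=2^{|V|}\,2^{\ell}\,4^{\mathbf 1[\mathrm{Cross}]},
\end{equation}
where $\mathrm{Cross}$ is the event that a cluster contains two independent non-contractible cycles. On a planar graph the last factor is absent. So $\omega$ follows the critical random-cluster measure with $q=4$, up to a density between $\frac14$ and $4$ on the torus.

We use the FKG inequality, the Markov property and the comparison between boundary conditions \cite{Gri06}, together with the following consequences of \cite{DST17}.
\begin{itemize}
\item[(R1)] A tube of fixed shape at macroscopic distance from the boundary is crossed lengthwise by an open path with probability at least $c>0$, for all boundary conditions. By comparison, the tube may meet a wired part of the boundary if the path is stopped there. The dual statements hold too.
\item[(R2)] Changing the boundary conditions outside a disc $2B$ changes the law in $B$ by a bounded density.
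\item[(R3)] The number of strands crossing a fixed annulus is tight, and so is the family of loops \cite{AB99}.
\end{itemize}
By (R3), the windings $(m,n)$ are tight on tori whose modulus converges.

Let $\bbP_\D$ be the uniform measure on oriented loop configurations in a lattice approximation of the unit disc $\D$, with height $0$ on the boundary. We take this approximation symmetric about the row $y=0$. We \emph{mark} each loop with the heights on its two sides.

\begin{theorem}[\cite{ADCHLM26a,ADCHLM26b}]\label{thm:input}
Under $\bbP_\D$, the height function and the marked loops converge jointly to $(h,\Gamma)$. Here $h$ is the Dirichlet GFF with formal density $\exp(-\frac\pi4\int|\nabla h|^2)$, and $\Gamma$ is the nested CLE(4) of its level loops.
\end{theorem}

The field may be tested against smooth densities on open sets or on horizontal segments. The convergence is joint because the height function is the signed sum of the indicators of the loops, and small loops contribute little variance. The loops of $\Gamma$ are simple and disjoint, and finitely many have diameter above any given $\eps>0$ \cite{SW12}. The pair $(h,\Gamma)$ is conformally invariant, and $\Gamma$ is a measurable function of $h$ \cite{ASW19}.

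For a smooth compactly supported function $\varphi$, set $X_\varphi:=\langle h,-\Delta\varphi\rangle$. For an open set $O\subset\D$, the variables $X_\varphi$ with $\varphi\in C_c^\infty(O)$ generate the Dirichlet part of $h$ in $O$, which is independent of $h$ outside $O$.

\subsection{A bound on the trace}

Write $\Lambda_m:=\Lambda_{m,0}$ and $\Lambda:=\max_m\Lambda_m$.

\begin{lemma}\label{lem:trace}
We have $\Lambda=\Lambda_0$. For each $t>0$ there is $C$ such that $\Tr T^M\le C\Lambda^M$ for all large $N$ and all even $M\ge tN$.
\end{lemma}

\begin{proof}
Non-contractible loops are parallel and come in even number. Given the unoriented loops, $m$ is therefore a multiple of a centred binomial variable, and $m=0$ is the most likely value. Letting $M\to\infty$ gives $\Lambda_m\le\Lambda_0$.

For the second claim we may assume $M\asymp N$. Let $W$ be a cylinder of circumference $N$ and height about $M/2$. Let $Z_W(\alpha,\beta)$ be its random-cluster partition function with planar boundary conditions $\alpha$ at the bottom and $\beta$ at the top, and let $0$ denote the free condition. We claim that
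\begin{equation}\label{eq:factor}
Z_W(\alpha,\beta)\,Z_W(0,0)\asymp Z_W(\alpha,0)\,Z_W(0,\beta).
\end{equation}
Let $\phi$ be the free measure on $W$, and set $w_{\alpha\beta}:=4^{k_{\alpha,\beta}-k_{0,0}}$, where $k_{\alpha,\beta}$ counts clusters after wiring. Then $Z_W(\alpha,\beta)=Z_W(0,0)\,\phi[w_{\alpha\beta}]$. The functions $w_{\alpha0}$ and $w_{0\beta}$ are increasing, and $w_{\alpha\beta}\ge w_{\alpha0}w_{0\beta}$. The FKG inequality gives the lower bound in \eqref{eq:factor}.

Let $A$ be the event that no open path crosses $W$. By (R1), $\phi[w_{\alpha\beta}]\le C\phi[w_{\alpha\beta}\mathbf 1_A]$, and on $A$ we have $w_{\alpha\beta}=w_{\alpha0}w_{0\beta}$. Reveal the clusters of the bottom. They determine $w_{\alpha0}$ and leave a free measure on a smaller graph, under which $w_{0\beta}$ has mean at most $\phi[w_{0\beta}]$. This gives the upper bound.

Now split the $N\times M$ torus into $W$ and a second cylinder $W'$. With probability at least $c$, no strand crosses $W'$, and then $W'$ induces planar conditions $(\alpha,\beta)$ on $W$. Take two such configurations and glue the four cylinders into one torus of height $2M$. By \eqref{eq:factor}, $Z_W(\alpha,\beta')Z_W(\alpha',\beta)\ge cZ_W(\alpha,\beta)Z_W(\alpha',\beta')$. Summing gives $\Tr T^{2M}\ge c(\Tr T^M)^2$. Since $\Tr T^{2M}\le\Lambda^M\Tr T^M$, the claim follows.
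\end{proof}

\subsection{The loops are local functions of the field}

The next proof uses reflection positivity in the manner of \cite{DKLM26}.

\begin{lemma}\label{lem:local}
Let $B$ be a disc with $\overline B\subset\D$. The marked arcs of $\Gamma$ in $B$ are determined by the restriction of $h$ to any neighbourhood of $\overline B$.
\end{lemma}

\begin{proof}
Let $F$ be a bounded continuous function of finitely many $X_\varphi$, with the $\varphi$ supported in the open upper half-disc, and centred under the limit law. Let $\theta F$ be its mirror image. Under $\bbP_\D$, the two halves are independent given the row $y=0$, with the same law up to reflection. Hence
\[
\E\big[\E[F\mid\text{row }0]^2\big]=\E[F\cdot\theta F]\longrightarrow0,
\]
because $F$ and $\theta F$ are independent in the limit. So $F$ is asymptotically uncorrelated with every bounded function of the lower half. In the limit, the Dirichlet part of $h$ in the upper half is therefore independent of the pair formed by the field and the marked arcs in the lower half. Since $\Gamma$ is a function of $h$, those arcs are a function of the field in the lower half.

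By conformal invariance, the same is true of every hyperbolic half-plane $\mathcal H\subset\D$. Thus, if $\varphi\in C_c^\infty(\D\setminus\overline{\mathcal H})$, the fields $h$ and $h+\varphi$ almost surely have the same marked arcs in $\mathcal H$. Their laws are equivalent, so such shifts can be composed. The disc $B$ is hyperbolically convex. Hence any $\varphi\in C_c^\infty(\D\setminus\overline B)$ is a finite sum of functions, each supported away from a half-plane containing $B$. The arcs in $B$ are therefore invariant under all these shifts, and so they do not depend on the Dirichlet part of $h$ outside $\overline B$.
\end{proof}

Fix an integer $K\ge1$. From now on, heights on the torus are taken modulo adding multiples of $2K$. Let $\bbP$ be the uniform measure on oriented loop configurations of the torus with $s=0$ and $M/N\to t$, conditioned on $n\in K\Z$, with a uniform additive constant in $2\Z/2K\Z$. The conditioning has probability bounded below, since (R1) gives a positive probability to $\mathrm{Cross}$, on which $n=0$.

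\begin{lemma}\label{lem:contig}
Let $B$ be a small disc of the torus, identified with a disc centred at $0$ in $\D$. Lift the heights so that their average over $B$ lies in $[0,2K)$. If a sequence of events depending on the marked configuration in $B$ has $\bbP_\D$-probability tending to $0$, then its $\bbP$-probability tends to $0$.
\end{lemma}

\begin{proof}
Reveal the unoriented strands that meet $B$, and follow them until they close up or reach $\partial(2B)$. By (R2), the laws of the revealed picture under the two measures have bounded densities with respect to each other. By Theorem~\ref{thm:input}, after a generic choice of radii, the ends on $\partial(2B)$ are bounded in number and macroscopically separated with high probability.

The marked configuration in $B$ is determined by this picture and three further pieces of data:
\begin{itemize}
\item the orientations of the closed loops, which are independent and fair under both measures;
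\item the orientations of the strands that end on $\partial(2B)$;
\item the height of one face on the outer boundary of the picture, which is tight under $\bbP$ by our choice of lift.
\end{itemize}
It suffices to show that any admissible value of the last two has conditional probability at least $c$ under $\bbP_\D$.

There are as many incoming as outgoing ends, so some non-crossing pairing matches each incoming end with an outgoing one. The boundary arcs between the ends are alternately wired and free. By (R1), with probability at least $c$ we realise this pairing by joining wired arcs with open paths and free arcs with dual paths in disjoint tubes. In further annuli we create any given number of surrounding loops. The fair orientations then produce the prescribed data with probability at least $c$.
\end{proof}

Lemma~\ref{lem:contig} shows that the field is tight under $\bbP$, and that every joint limit $(h,\Gamma)$ is locally absolutely continuous with respect to the pair in Theorem~\ref{thm:input}. In particular, the limiting loops on the torus are simple, disjoint and locally finite. By Lemma~\ref{lem:local}, their marked arcs in an open set are determined by the field in that set.

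\subsection{Conditional expectations are macroscopic}

Consider open sets $U'\Subset U\Subset V$. They are either concentric discs under $\bbP_\D$, or horizontal slabs going around the torus under $\bbP$. Reveal the marked configuration outside $V$, and follow each strand entering $V$ until it leaves $V$ or hits $U$. Let $\calF_N$ be the $\sigma$-field of what has been revealed. We choose the widths of $U$ and $V$ generically, so that almost surely no limiting loop touches their boundaries without crossing.

This exploration produces the flower domains of \cite{DM22}; see \cite{AMY25} for its continuum version and \cite{OAI26b} for an approximation of a similar kind in the Ising model.

\begin{proposition}\label{prop:macro}
Let $G_N$ be uniformly bounded functions of the heights in $U'$. In any joint limit, $\E[G_N\mid\calF_N]$ is a measurable function of the field outside $U'$.
\end{proposition}

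\begin{proof}
Let $A$ be the revealed set and $\calD$ the unrevealed component containing $U$. Call \emph{tips} the points where revealed strands hit $U$. They cut $\partial\calD$ into \emph{petals}, alternately wired and free; a boundary component without tips is a single petal. The height is constant along each petal. The unrevealed strands joining tips are called \emph{chords}. A component of $\calD\setminus U$ is called a \emph{bay}. Since the tips lie on $\partial U$, each bay touches only one petal, and we call it wired or free accordingly.

\medskip\noindent\emph{Step 1: reduction to a random-cluster measure.}
Let $\phi_\calD$ be the random-cluster measure on $\calD$ in which each wired petal is wired separately. Sample $\phi_\calD$ and orient all loops and chords with fair coins. The law given $\calF_N$ is obtained by reweighting this law by
\[
w:=2^{-j}\,\mathbf 1[\text{the chords agree with the orientations of the tips, and }n\in K\Z],
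\]
where $j$ is the number of cycles formed by the chords and the wiring. In the disc case the condition on $n$ is dropped.

The number $\nu$ of tips is tight. Before any conditioning on orientations, the conditional law of the unoriented loops in $\calD$ is within a factor $2^\nu$ of $\phi_\calD$. The orientations of the tips and the residue of $n$ take at most $2^\nu K$ values, and the value that occurs is unlikely to have a small conditional probability. So, with high probability, the mean of $w$ is bounded below. It is therefore enough to approximate in total variation, under $\phi_\calD$, the joint law of the following \emph{bulk data}: the configuration in $U'$, the pairing of the tips by the chords, and the topological position relative to $U'$ of the chords and of the loops that meet or surround $U'$ or are non-contractible.

For a tip $z$, let $C_\rho$ be the arc in $\calD$ of the circle of radius $\rho$ around $z$ that passes through $U$. It joins a wired petal to a free petal. Let $\calD_\rho$ be the part of $\calD$ that it cuts off around $z$. We choose small scales
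\[
R\gg R'\gg r\gg r_0\gg\delta\gg\eps
\]
in this order, and then let $N\to\infty$. The limiting loops are simple, disjoint and locally finite, so the following hold with probability arbitrarily close to one.
\begin{itemize}
\item[(a)] The sets $\calD_R$ of the different tips are disjoint and avoid $U'$. Each $\calD_r$ contains all points of $\calD$ within distance $2r_0$ of its tip.
\item[(b)] For each tip, only one strand runs from $C_{R'}$ to $C_R$.
\item[(c)] Outside the balls of radius $r_0/2$ around the tips, $A$ is at distance more than $2\eps$ from $U$, from the chords, and from the unrevealed loops of diameter at least $\delta$.
\end{itemize}
By the comparison above, (b) and (c) also hold with high $\phi_\calD$-probability.

\medskip\noindent\emph{Step 2: coarse-graining the petals.}
Take a generic grid of mesh $\eps$, and consider the squares that meet $A$ and avoid the balls of radius $r_0$ around the tips. In these squares, force the edges of free bays to be closed and the edges of wired bays to be open. We claim that this changes the law of the bulk data very little.

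First force the closed edges, using the increasing coupling that reveals the open clusters of these edges in the larger configuration. The two configurations agree outside those clusters. If one of the clusters had diameter at least $\delta$, the loop or chord separating it from the free petal would violate (c). So, with high probability, only loops of diameter at most $2\delta$ near the petals are modified. Then force the open edges by the dual argument. The dual clusters involved are not affected by the first modification, since they lie in other bays and $\delta\ll r_0$. This proves the claim.

Let $\Xi$ record the squares that meet $A$, the squares containing the tips, the orientations of the tips, and the heights of the petals. Centre the circles $C_\rho$ at grid points. By (a), the modified domain outside the sets $\calD_r$, together with the type of each piece of its boundary, is determined by $\Xi$.

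\medskip\noindent\emph{Step 3: forgetting the tips.}
Work in the modified domain near one tip. Let $g$ be an increasing function with values in $[0,1]$ of the edges outside $\calD_{R'}$. For $\rho\le R'$, let $[a_\rho,b_\rho]$ be the smallest interval containing the expectations of $g$ in the complement of $\calD_\rho$, under all boundary conditions on $C_\rho$. Here a boundary condition may also wire vertices of $C_\rho$ to the wired petal. We claim that, for $r\le\rho\le R'/8$,
\begin{equation}\label{eq:contract}
b_\rho-a_\rho\le(1-c)(b_{8\rho}-a_{8\rho}).
\end{equation}

Split $C_{2\rho}$ at the midpoint of its part in $U$. Wire the half adjacent to the wired petal to that petal, and leave the other half free. Let $\gamma$ be the expectation of $g$ under this boundary condition. Let $S$ be the event that an open path in $\calD_{4\rho}\setminus\calD_{2\rho}$ joins the wired petal to the free half of $C_{2\rho}$. The path can be sought in a tube that lies in $U$ and in the wired bay. So $S$ has probability at least $c$ by (R1), whatever the condition on $C_\rho$.

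On $S$, explore from the inside up to the innermost such path. The remaining domain is wired along the path, and has some boundary condition on the rest of the free half of $C_{2\rho}$. It therefore dominates the measure defining $\gamma$, and the conditional expectation of $g$ is at least $\gamma$. Off $S$, it is at least $a_{8\rho}$. Since $\gamma\ge a_{8\rho}$, we get $a_\rho\ge c\gamma+(1-c)a_{8\rho}$. The dual argument gives $b_\rho\le c\gamma+(1-c)b_{8\rho}$, and \eqref{eq:contract} follows.

Thus $b_r-a_r\le C(r/R')^c$ for every $g$. The density of any boundary condition on $C_r$ with respect to the free one is increasing, and so is the density of the marginals outside $\calD_{R'}$. The total variation distance between these marginals is therefore attained on an increasing event, and is at most $C(r/R')^c$. We may thus replace the contents of $\calD_r$ by free boundary conditions on $C_r$, one tip at a time. By (b), the bulk data are determined with high probability by the configuration outside the sets $\calD_{R'}$.

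\medskip\noindent\emph{Step 4: conclusion.}
We have shown that $\E[G_N\mid\calF_N]$ is arbitrarily close in probability to a function $\Phi_N(\Xi)$. The variable $\Xi$ is tight in a countable set, so we may assume that $\Phi_N$ converges pointwise. Moreover $\Xi$ converges to a function of the marked arcs of $\Gamma$ outside $U$. By Lemmas~\ref{lem:local} and~\ref{lem:contig}, these arcs are determined by the field outside $U'$.
\end{proof}

\begin{corollary}\label{cor:gibbs}
Consider a joint limit under $\bbP$, and a horizontal slab $S$. Given the field outside $S$ and the height difference across $S$, the field in $S$ is the harmonic extension of its boundary values plus an independent Dirichlet GFF. The same is true if $\bbP$ is reweighted by a density that is bounded in $L^2$ and depends only on heights outside $S$.
\end{corollary}

\begin{proof}
Work first under $\bbP_\D$ with small discs. Let $F$ be a bounded continuous function of finitely many $X_\varphi$ supported in $U'$, centred under the limit law, and let $J$ be a joint limit of $\E[F\mid\calF_N]$. By Proposition~\ref{prop:macro}, $J$ is independent of $F$, so $\E[J^2]=\E[JF]=0$. Hence the expectation of $F$ given the heights outside $V$ tends to $0$ in probability.

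This conditional expectation depends only on the heights along $\partial V$, and it is the same function under $\bbP$. By Lemma~\ref{lem:contig}, it also tends to $0$ under $\bbP$, and under the reweighted measure when $V\subset S$. So, in each small disc $V$, the Dirichlet part of the limit field is a GFF independent of the field outside. By local absolute continuity, the harmonic part is a function of the field outside, as it is for the GFF.

The limit law therefore satisfies the Cameron--Martin formula for shifts supported in small discs of $S$. By a partition of unity, it does so for all shifts in $C_c^\infty(S)$. This characterises the conditional law in $S$.
\end{proof}

\subsection{The eigenvectors of the transfer matrix}

In this subsection, $T^2$ acts on the height functions $\zeta$ of an even row, modulo adding multiples of $2K$. It is symmetric and positive semi-definite. Its top eigenvalue in the sector $m$ is still $\Lambda_m^2$, and Lemma~\ref{lem:trace} still holds with a constant depending on $K$. We fix a sector $m$ such that
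\begin{equation}\label{eq:sector}
\liminf_{N\to\infty}(\Lambda_m/\Lambda)^N>0 .
\end{equation}
Let $\psi>0$ be the normalised Perron eigenvector in this sector. Let $\bbQ$ be the law on the infinite cylinder of the stationary reversible chain with kernel
\[
P_N(\zeta,\zeta'):=\Lambda_m^{-2}\,T^2(\zeta,\zeta')\,\psi(\zeta')/\psi(\zeta)
\]
and invariant measure $\pi:=\psi^2$, completed by the odd rows and the loops.

The macroscopic profile $\xi$ of a row is described by its sector, by the mean $Y\in\mathbb R/2K\Z$ of $x\mapsto\zeta(Nx)-2mx$, and by the other Fourier coefficients of this function. A \emph{macroscopic function} is a bounded continuous function of finitely many of these quantities.

Take an even $k\asymp N$, and consider $\bbP$ with $M=4k$. Let $\chi$ be a real normalised eigenvector in the sector $m$, with eigenvalue $\lambda^2$, and assume that $(\lambda/\Lambda)^N$ is bounded below. Denote the rows by $\zeta_y$, and set
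\[
G_\chi:=\Lambda^{2k}\,\frac{\chi(\zeta_{-k})\,\psi(\zeta_k)}{T^{2k}(\zeta_{-k},\zeta_k)} .
\]
Under $\bbP$, the triple $(\zeta_{-k},\zeta_0,\zeta_k)=(a,\zeta,b)$ has probability $T^k(a,\zeta)T^k(\zeta,b)T^{2k}(b,a)/\Tr T^M$. Let $\mu$ be the law of $\zeta_0$. Summing over $a$ and $b$ gives
\begin{equation}\label{eq:G}
\E[G_\chi^2]\le1,\qquad
\E[G_\chi\mid\zeta_0]=\frac{\Lambda^{2k}\lambda^k\Lambda_m^k}{\Tr T^M}\cdot\frac{\chi\psi}{\mu}(\zeta_0).
\end{equation}
The prefactor is bounded above and below by Lemma~\ref{lem:trace}. Also $\mu(\zeta)=T^M(\zeta,\zeta)/\Tr T^M$, so
\begin{equation}\label{eq:dom}
\chi^2\le C\mu\qquad\text{and}\qquad\psi^2\le C\mu .
\end{equation}
Between the rows $-k$ and $k$, the law $\bbQ$ is $\bbP$ reweighted by a bounded multiple of $G_\psi$. Corollary~\ref{cor:gibbs} therefore applies to $\bbQ$ in every slab.

\begin{lemma}\label{lem:gauss}
Under $\bbQ$, the profiles $(\xi_t)_{t\in\mathbb R}$ converge to the following stationary Markov process. The mean $Y_t$ is a Brownian motion on $\mathbb R/2K\Z$ with variance $2/\pi$ per unit time. For each $j\ge1$, the two real Fourier coefficients of frequency $j$ are Ornstein--Uhlenbeck processes with rate $2\pi j$. All these processes are independent.
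\end{lemma}

\begin{proof}
Apply Corollary~\ref{cor:gibbs} to the slab $|t|<L$ and let $L\to\infty$. The boundary profiles are tight by stationarity, so the non-zero modes of their harmonic extension vanish in the limit. These modes are therefore stationary Ornstein--Uhlenbeck processes. The real-valued increments of $Y$ are those of a Brownian bridge with a random slope. This slope is tight in $L$, because $Y_1-Y_0$ is finite. Hence $Y_t-Y_0=B_t+vt$, where $B$ is a Brownian motion and $v$ is an independent random variable. Moreover, $Y_0$ is uniform and independent of the rest, since the variance of the bridge diverges.

On the lattice, $Y_t-Y_0$ and $Y_{-t}-Y_0$ are independent and identically distributed given the row $\zeta_0$. Thus
\[
\E\Big[\tanh\Big(\frac{Y_t-Y_0}t\Big)\tanh\Big(\frac{Y_{-t}-Y_0}t\Big)\Big]\ge0
\]
in the limit. As $t\to\infty$, the left side tends to $-\E[\tanh^2v]$. So $v=0$.
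\end{proof}

Let $\Pi$ be the invariant law of this process and $(\mathcal P_t)$ its semigroup. By Corollary~\ref{cor:gibbs} and the Feldman--H\'ajek theorem, the limit under $\bbP$ of the field in a thin slab, restricted to the sector $m$, is absolutely continuous with respect to this Gaussian process. This has two consequences. The limit law of $\xi_0$ in the sector $m$ is absolutely continuous with respect to $\Pi$. And, by Blumenthal's law, a variable that is determined by the field in every neighbourhood of the line $t=0$ is a function of $\xi_0$.

\begin{lemma}\label{lem:eigen}
Along a subsequence, there is $F\in L^2(\Pi)$ with the following property. For every $\eps>0$, some macroscopic function $\Phi$ satisfies
\[
\|F-\Phi\|_{L^2(\Pi)}<\eps\qquad\text{and}\qquad\limsup_{N\to\infty}\|\chi/\psi-\Phi\|_{L^2(\pi)}<\eps .
\]
\end{lemma}

\begin{proof}
Let $G_N$ be uniformly bounded functions of $(\zeta_{-k},\zeta_k)$. Choose triples of slabs $U_j'\Subset U_j\Subset V_j$ with $V_j\Subset U'_{j+1}$, whose complements shrink to the line $t=0$. The corresponding $\sigma$-fields $\calF_N^j$ decrease with $j$, and $\zeta_0$ is measurable with respect to each of them. Let $J_j$ be joint limits of $\E[G_N\mid\calF^j_N]$. For $l>j$ we have $\|J_j-J_l\|_2^2=\|J_j\|_2^2-\|J_l\|_2^2$, so $J_j$ converges in $L^2$.

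By Proposition~\ref{prop:macro}, the limit is determined by the field in every neighbourhood of the line. It is therefore a function of $\xi_0$, and can be approximated by a macroscopic function $\Phi$. Since $\Phi$ is a function of $\zeta_0$,
\[
\big\|\E[G_N\mid\zeta_0]-\Phi\big\|_2\le\big\|\E[G_N\mid\calF_N^j]-\Phi\big\|_2 ,
\]
and the right side is small when $j$ and then $N$ are large.

Apply this to truncations of $G_\chi$ and $G_\psi$. By \eqref{eq:G} and \eqref{eq:dom}, the bounded functions $\rho_\chi:=\chi\psi/\mu$ and $\rho_\psi:=\psi^2/\mu$ can be approximated in $L^1(\mu)$ by macroscopic functions. They converge jointly with $\xi_0$ to functions $R_\chi(\xi_0)$ and $R_\psi(\xi_0)$.

By Lemma~\ref{lem:gauss}, $R_\psi$ is the density of $\Pi$ with respect to the limit law of $\xi_0$. In the sector $m$, that law is absolutely continuous with respect to $\Pi$, so $R_\psi>0$ almost surely there. For small $\theta>0$, the set $\{\rho_\psi<\theta\}$ thus has small $\mu$-measure within the sector. By \eqref{eq:dom}, it carries little of the $L^2(\pi)$ norm of $\chi/\psi$, and it has small $\pi$-measure. Outside this set, $\chi/\psi=\rho_\chi/\rho_\psi$ is bounded. The lemma follows with $F=R_\chi/R_\psi$.
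\end{proof}

\begin{proposition}\label{prop:sector}
Assume \eqref{eq:sector}. If $(s+iM)/N\to\tau=u+it$, then for every $n\in\Z$,
\begin{equation}\label{eq:sectorlimit}
\frac{Z_{m,n}(N,M,s)}{\Lambda_m^M}\longrightarrow\frac1{\sqrt t}\,e^{-\pi(n-mu)^2/t}\prod_{j\ge1}\big|1-e^{2\pi ij\tau}\big|^{-2}.
\end{equation}
Moreover, the eigenvalues of $P_N^{N/2}$ converge, with multiplicities, to those of $\mathcal P_1$.
\end{proposition}

\begin{proof}
Consider a subsequence along which all the ordered eigenvalues of $P_N^{N/2}$ converge. By Lemma~\ref{lem:trace}, finitely many limits exceed any given positive number. By Lemma~\ref{lem:eigen}, orthonormal eigenfunctions with positive limiting eigenvalues converge to orthonormal functions in $L^2(\Pi)$. For macroscopic functions, Lemma~\ref{lem:gauss} gives
\[
\langle\Phi,P_N^{N/2}\Phi'\rangle_\pi\longrightarrow\langle\Phi,\mathcal P_1\Phi'\rangle_\Pi .
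\]
So the limits are eigenfunctions of $\mathcal P_1$, with the limiting eigenvalues. If $F\in L^2(\Pi)$ is orthogonal to all of them, approximating $F$ by macroscopic functions in the same display shows that $\langle F,\mathcal P_1F\rangle=0$. Since $\mathcal P_1$ is positive and injective, $F=0$. This proves the second claim.

The sum $K\sum_{n'\equiv n\ (K)}Z_{m,n'}/\Lambda_m^M$ is the trace of $P_N^{M/2}$ composed with the translation by $s$ and the height shift by $2n$. These two operators are unitary and commute with $P_N$. By Lemma~\ref{lem:eigen}, their matrices on each limiting eigenspace converge. The high eigenvalues contribute little to the trace, by Lemma~\ref{lem:trace} applied at time $t/2$.

The trace therefore converges to the corresponding trace for $\mathcal P_t$, which factorises over the modes. The frequency $j$ is rotated by the angle $2\pi ju$ and contributes $|1-e^{2\pi ij\tau}|^{-2}$. The mean is shifted by $2mu$ under the translation, and contributes
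\[
2K\sum_{n'\equiv n\ (K)}\frac1{\sqrt{4t}}\,e^{-\pi(n'-mu)^2/t}.
\]
Finally, the winding $n'$ is tight and $Z(N,M,s)\le\Tr T^M\le C\Lambda_m^M$. Letting $K\to\infty$ gives \eqref{eq:sectorlimit}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Exchanging the two axes gives the exact identity
\begin{equation}\label{eq:S}
Z_{m,n}(N,M,0)=Z_{n,m}(M,N,0).
\end{equation}
The sector $m=0$ satisfies \eqref{eq:sector} by Lemma~\ref{lem:trace}. For $m=n=u=0$, the right side of \eqref{eq:sectorlimit} equals $e^{-\pi t/6}/(\sqrt t\,\eta(it)^2)$, and $\sqrt t\,\eta(it)^2$ is invariant under $t\mapsto1/t$. Set $f_N:=\frac1N\log\Lambda_0(N)$. Taking $M=2N$ in \eqref{eq:S} gives
\[
2N^2(f_N-f_{2N})\longrightarrow\frac\pi6\Big(2-\frac12\Big)=\frac\pi4 .
\]
By Lemma~\ref{lem:trace} and \eqref{eq:f}, $f_N\to f$. Summing over the sizes $2^jN$, we find
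\begin{equation}\label{eq:c}
\log\Lambda_0=fN+\frac{\pi}{6N}+o\Big(\frac1N\Big).
\end{equation}

Next fix $m$. By \eqref{eq:S} and Proposition~\ref{prop:sector} in the sector $0$, we have $Z_{m,0}(N,N,0)=Z_{0,m}(N,N,0)\ge c\Lambda^N$. On the other hand, $Z_{m,0}(N,N,0)\le C(\Lambda_m/\Lambda)^{N/4}\Lambda^N$ by Lemma~\ref{lem:trace}. So every sector satisfies \eqref{eq:sector}. Applying \eqref{eq:sectorlimit} to both sides of $Z_{m,0}=Z_{0,m}$ now gives
\begin{equation}\label{eq:m}
(\Lambda_m/\Lambda_0)^N\longrightarrow e^{-\pi m^2}.
\end{equation}
Inserting \eqref{eq:c} and \eqref{eq:m} in \eqref{eq:sectorlimit} yields $e^{-fMN}Z_{m,n}\to\calZ^1_{m,n}(\tau)$. We may sum over $(m,n)$ because the windings are tight.
\end{proof}

\section{Proof of the corollaries and of Theorem~\ref{thm:heis}}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
Take $K=1$ in Proposition~\ref{prop:sector}. The function $e^{i\pi eY}$ is an eigenfunction of $\mathcal P_1$ with eigenvalue $e^{-\pi e^2}$. The Ornstein--Uhlenbeck modes contribute the eigenvalues $e^{-2\pi(a+b)}$, with $p(a)p(b)$ eigenfunctions for each pair $(a,b)$. Combining this with \eqref{eq:c} and \eqref{eq:m} gives the claim in each sector. Since $m$ is tight on the $N\times N$ torus, $\sum_{|m|>m_0}(\Lambda_m/\Lambda)^N$ is uniformly small for large $m_0$. So only finitely many sectors contribute to any given part of the spectrum.
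\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
Identify the Potts lattice with the lattice of even faces. Then $L\mathbb L$ has a basis $(N,0),(s,M)$ with even entries proportional to $L$, and $MN=2|V_L|$. By the random-cluster expansion and \eqref{eq:euler},
\[
Z_{\rm Potts}(G_L)=\sum_\omega2^{|\omega|}4^{k(\omega)}=2^{|V_L|}\Big(Z+\tfrac32Z_\emptyset\Big).
\]
Here $Z_\emptyset$ is the total weight $\sum2^\ell$ of the configurations without non-contractible loops. We used that, by duality, exactly half of this weight lies on $\mathrm{Cross}$.

If there are $2j$ non-contractible loops, then $(m,n)$ is $d$ times a primitive vector, where $2d$ is the sum of their orientations. The sum of $(-1)^d$ over these orientations is $(i-i)^{2j}$, which vanishes unless $j=0$. Moreover, $d$ is even exactly when $m$ and $n$ are both even. Hence $Z_\emptyset=2\sum_{m,n}Z_{2m,2n}-Z$. Since $2\calZ^1_{2m,2n}=\calZ^4_{m,n}$, Theorem~\ref{thm:main} gives $e^{-fMN}Z_\emptyset\to\calZ^4-\calZ^1$. This proves the first claim. The probability of $\mathrm{Cross}$ is $2Z_\emptyset/(Z+\frac32Z_\emptyset)$, which gives the formula stated after the corollary.

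The Potts transfer matrix of width $N$ is positive definite. Let $y_i$ be the $N$-th powers of its eigenvalues, divided by $(2e^{2f})^{N^2}$. Applying the first claim to the $N\times tN$ torus gives $\sum_iy_i^t\to\calZ_{\rm Potts}(it)$ for every integer $t\ge1$. So the finite measures $\sum_iy_i\delta_{y_i}$ have bounded supports and converging moments. This implies the convergence of each $y_i$.
\end{proof}

It remains to pass from $T$ to $H_N$. The two operators have the same eigenvectors, and we must show that they order the low-lying ones in the same way. We use the fusion relation, in the spirit of \cite{KP92}, together with a unitarity bound that holds for every eigenvector.

\begin{proof}[Proof of Theorem~\ref{thm:heis}]
Define
\[
t(\lambda):=\operatorname{tr}_{\mathbb C^2}\prod_{j=1}^N\Big(\lambda+\frac i2\,\vec\sigma_0\cdot\vec\sigma_j\Big),
\qquad
t_2(\lambda):=\operatorname{tr}_{\mathbb C^3}\prod_{j=1}^N\big(\lambda+i\,\vec J_0\cdot\vec\sigma_j\big),
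\]
where the traces are over the auxiliary space $0$, and $\vec J$ denotes the spin-one matrices. We use the following classical facts \cite{KR87,Fad96}. These operators commute, they preserve the sectors, and they are Hermitian for real $\lambda$. In each sector, $t(0)$ is conjugate to $\pm2^{-N}T$. Furthermore,
\begin{gather}
i\,t'(i/2)\,t(i/2)^{-1}=2H_N+N/2,\label{eq:ham}\\
t(\lambda+i/2)\,t(\lambda-i/2)=(\lambda^2+1)^N+\lambda^Nt_2(\lambda).\label{eq:fusion}
\end{gather}
Fix a joint eigenvector. From now on $t$ and $t_2$ denote its eigenvalues, which are real polynomials. Set $y(\lambda):=\lambda^Nt_2(\lambda)/(\lambda^2+1)^N$.

\medskip\noindent\emph{A bound on $y$.}
The operator $\vec J\cdot\vec\sigma$ has eigenvalues $1$ and $-2$. So, for $\lambda=x+i/2$ with $x$ real, each factor in $t_2$ is $\sqrt{x^2+9/4}$ times a unitary operator. This gives $|y|\le3$ on the lines $\Im\lambda=\pm\frac12$. Between these lines, $y$ is bounded and holomorphic, with a zero of order at least $N$ at $0$. The function $\tanh(\pi\lambda/2)$ has modulus one on the lines and vanishes only at $0$. By the maximum principle,
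\begin{equation}\label{eq:y}
|y(\lambda)|\le3\,|\tanh(\pi\lambda/2)|^N\qquad\text{for }|\Im\lambda|\le\tfrac12 .
\end{equation}

\medskip\noindent\emph{Two formulas.}
Let
\[
\kappa(\lambda):=2\,\frac{\Gamma(\frac54+\frac{i\lambda}2)\,\Gamma(\frac54-\frac{i\lambda}2)}{\Gamma(\frac34+\frac{i\lambda}2)\,\Gamma(\frac34-\frac{i\lambda}2)},
\qquad w(\lambda):=\frac{t(\lambda)}{\kappa(\lambda)^N}.
\]
The function $\kappa$ has no zero or pole in the strip. It satisfies $|\kappa(x\pm i/2)|^2=x^2+1$, $2\kappa(0)=e^f$ and $i\kappa'(i/2)/\kappa(i/2)=1-2\log2$. So $w$ is holomorphic in the closed strip and tends to $2$ at both ends. By \eqref{eq:fusion}, $|w(x\pm i/2)|^2=1+y(x)$.

Let $\lambda_T$ be the modulus of the eigenvalue of $T$, and let $E$ be the eigenvalue of $H_N$. Using \eqref{eq:ham}, set
\begin{align*}
X&:=-\log|w(0)|=fN-\log\lambda_T,\\
D&:=\partial_v\log|w(iv)|\Big|_{v=1/2}=2\Big(E-N\big(\tfrac14-\log2\big)\Big).
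\end{align*}
Let $\theta$ run over the zeros of $t$ in the open strip, and write $z=e^{\pi\theta}$. The Poisson--Jensen formula in the strip and its normal derivative at $i/2$ give
\begin{align}
X&=\sum_\theta\frac12\log\Big(1+\frac{4\Re z}{|z-1|^2}\Big)-\int_{\mathbb R}\frac{\log(1+y(x))}{2\cosh\pi x}\,dx,\label{eq:X}\\
D&=\sum_\theta\frac{2\pi\Re z}{|z-i|^2}-\int_{\mathbb R}\frac{\pi\cosh\pi x}{2\sinh^2\pi x}\,\log(1+y(x))\,dx.\label{eq:D}
\end{align}
The last integral converges at $0$ by \eqref{eq:y}.

\medskip\noindent\emph{Comparison.}
In both formulas, the zeros and the negative part of $\log(1+y)$ contribute non-negative amounts. By \eqref{eq:y}, the positive part contributes $O(1/N)$. Put $L:=\frac1{2\pi}\log N$. Again by \eqref{eq:y}, the integrals over $[-L,L]$ are $o(1/N)$.

Suppose that $X\le C/N$ or that $D\le C/N$. We claim that, for large $N$, no zero satisfies $|\Re\theta|\le L$. Such a zero with $|\Im\theta|\le\frac14$ would contribute at least $cN^{-1/2}$ to both $X$ and $D$, which is impossible. Such a zero with $\frac14\le\Im\theta<\frac12$ would give $y(\theta-i/2)=-1$ by \eqref{eq:fusion}. This contradicts \eqref{eq:y}, whose right side is at most $3e^{-c\sqrt N}$ at that point. The case $\Im\theta\le-\frac14$ is symmetric.

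For $|\Re\theta|>L$ and $|x|>L$, each term of \eqref{eq:D} is $\pi+o(1)$ times the corresponding term of \eqref{eq:X}, uniformly. The absolute values of these terms add up to $O(1/N)$. Therefore
\[
D=\pi X+o(1/N),
\]
uniformly over the eigenvectors for which $X\le C/N$ or $D\le C/N$. The low-lying eigenvectors of $H_N$ and of $T$ are thus the same, and they satisfy
\[
E-N\Big(\frac14-\log2\Big)=\frac\pi2\,\big(fN-\log\lambda_T\big)+o\Big(\frac1N\Big).
\]
The theorem follows from Corollary~\ref{cor:spectrum}.
\end{proof}

\end{document}
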